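# Inelastic collisions of solitons for the NLS equation with point interactions on a star graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solitons of the focusing NLS equation with subcritical power which run into the vertex of a star graph carrying a $\delta$- or $\delta'$-interaction. Neither the speed nor the strength of the interaction is assumed large or small. We prove that an incoming soliton sends a positive amount of mass to infinity along every other edge. Unless the vertex is transparent, it does the same along its own edge, except possibly for finitely many speeds, and without exception in the cubic case. The method also shows that, for $3<p<5$, the collision of two solitons of equal mass on the line is inelastic for all speeds outside a discrete set.

## 1 Introduction

Point interactions model defects in optical media and junctions in networks. Let $\mathcal G$ be the star graph formed by $N$ half-lines with a common vertex. We consider

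$$
i\partial_t\mathbf U-\mathbf H\mathbf U+|\mathbf U|^{p-1}\mathbf U=0,\qquad \mathbf U=(u_j)_{j=1}^N,\qquad 1<p<5. \tag{1.1}
$$

The nonlinearity acts componentwise, and $\mathbf H=-d^2/dx^2$ carries a $\delta$-interaction of strength $\alpha$ or a $\delta'$-interaction of strength $\lambda$ (see Subsection 2.1).

The stability of standing waves located at the vertex was studied in [2] and by Angulo Pava and Goloshchapova [3]. These models were introduced, however, to answer a dynamical question: what happens to a soliton that meets the defect? Simulations show transmission, reflection, capture and splitting [5, 9]. The rigorous results known to us concern very fast or very slow solitons, or weak defects (see Subsection 2.2). They do not decide whether, at a given speed, a soliton can survive the collision intact. We answer this question here.

For $\kappa,v>0$, the free equation has the soliton

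$$
Q(t,x)=e^{i\Theta}\varphi(y),\qquad \Theta=(\kappa^2-v^2)t-vx,\qquad y=x+2vt,
$$

where $\varphi^{p-1}(y)=\frac{p+1}2\kappa^2\operatorname{sech}^2\big(\frac{p-1}2\kappa y\big)$. It approaches the vertex with speed $2v$.

Let $\mathbf a=(a_j)$, with $|a_j|\in\{0,1\}$. We call a solution of (1.1) *incoming* if, for some $\delta>0$,

$$
\|\mathbf U(t)-\mathbf aQ(t)\|_{H^1(\mathcal G)}=O(e^{\delta t})\qquad (t\to-\infty).
$$

Such solutions exist for all $\mathbf a,\kappa,v$ (Proposition 3.2). The mass escaping along the $j$-th edge with speed larger than $c$ is

$$
M_j(c)=\liminf_{t\to+\infty}\int_{ct}^\infty|u_j(t,x)|^2dx .
$$

The vertex is called *transparent* in the case $N=2$, $\alpha=0$, which is the free line.

**Theorem 1.1.** *Let $1<p<5$ and $N\ge2$. Let $\mathbf U$ be an incoming solution with $\mathbf a=(1,0,\dots,0)$. Then the following assertions hold.*

*(i) $M_j(c)>0$ for every $j\ge2$ and every $0<c<2v$.*

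*(ii) There is a finite set $\mathcal X_p$, depending only on $p$ and empty for $p=3$, with the following property. If the vertex is not transparent and $v/\kappa\notin\mathcal X_p$, then $M_1(c)>0$ for every $0<c<2v\min(1,p-1)$.*

Thus a soliton is never totally reflected and never totally captured. For $N\ge3$ it never emerges intact. For the cubic equation it splits among all the edges, at every speed and at every non-transparent vertex.

The second result concerns solitons which arrive simultaneously on all the edges.

**Theorem 1.2.** *Let $3<p<5$. There is a set $\mathcal Y_p$, depending only on $p$ and without accumulation points in $(0,\infty)$, with the following property. Let $N\ge1$, $v/\kappa\notin\mathcal Y_p$, and let $\mathbf U$ be an incoming solution with $|a_j|=1$ for all $j$. Then, on at least one edge, $M_j(c)>0$ for every $0<c<4v$.*

So the collision emits mass which travels faster than the solitons. The transparent vertex is allowed here, and this gives the inelasticity of collisions of two equal solitons for the pure power equation on the line (Corollary 6.2). The theorem is false for $p=3$, by integrability [18].

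The conclusions persist when the solitons start at a finite distance, as in [1, 10]. Fix a smooth cutoff $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

**Theorem 1.3.** *Let $\mathbf a,\kappa,v,j,c$ be such that Theorem 1.1 or Theorem 1.2 gives $M_j(c)>0$. There are $m_0,T>0$ such that, for every $t_0\le-T$, the solution with $\mathbf U(t_0)=\chi\,\mathbf aQ(t_0)$ satisfies $M_j(c)\ge m_0$.*

We do not estimate the size of the escaping mass, and we do not know whether the exceptional sets are empty. Collisions of two solitons with $p<3$, or with different masses, are not treated.

The proofs compare the remote past with the remote future. In the past, the solution contains explicit exponentials $e^{i\xi^2t-\xi x}$. We show that, if no mass escapes faster than $c$, then the solution has so much spatial decay that it cannot contain such an exponential moving faster than $c$.

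The idea of detecting inelasticity in the tails of a solution is due to Martel and Merle, who used it for the quartic KdV equation [14]. Their argument rests on a monotonicity property which the NLS equation lacks. We replace it by an almost convex functional, in the spirit of $N$-body scattering [8], followed by an iteration of De Giorgi type and by a variant of a weighted estimate of Kenig, Ponce and Vega [12]. No rate of convergence as $t\to+\infty$ is assumed.

The paper is organized as follows. Section 2 describes the model, earlier results and the linearized operator. Section 3 constructs incoming solutions and expands them. Section 4 proves the decay estimates. Section 5 contains the proofs of the theorems, and Section 6 applies them to equations on the line.

**Notation.** We write $F(z)=|z|^{p-1}z$, and $F'$, $F''$ for its real derivatives. By $\|\cdot\|$ we denote the $L^2$-norm. Throughout,

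$$
\bar p=\min(p,2),\qquad\beta=\tfrac{p-1}4,\qquad \zeta=\kappa-iv,\qquad \nu=2\kappa v,\qquad \varepsilon(t)=Ae^{i\zeta^2t},
$$

where $A^{p-1}=2(p+1)\kappa^2$. Thus $|\varepsilon|=Ae^{\nu t}$. For $0\le x\le2$ and $t\le0$ we have $Q=\varepsilon e^{\zeta x}+O(|\varepsilon|^p)$, and this expansion can be differentiated. The letter $\delta$ stands for small positive numbers, which may change from line to line.

## 2 Preliminaries

### 2.1 The NLS equation with point interactions on a star graph

The $\delta$-interaction, $\alpha\in\mathbb R$, is defined by the vertex conditions

$$
u_1(0)=\dots=u_N(0),\qquad \sum_j u_j'(0)=\alpha u_1(0).
$$

The $\delta'$-interaction, $\lambda\in\mathbb R\setminus\{0\}$, is defined by

$$
u_1'(0)=\dots=u_N'(0),\qquad \sum_j u_j(0)=\lambda u_1'(0).
$$

Let $\mathfrak h$ be the quadratic form of $\mathbf H$, and let $X$ be its domain with the $H^1$-norm. In the first case $X$ consists of the $H^1$-functions continuous at the vertex. In the second case $X=H^1(\mathcal G)$. In both cases $F$ maps $X$ into $X$. Equation (1.1) is globally well-posed in $X$ and conserves mass and energy, so its solutions are bounded in $X$ [2, 3].

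Let $\operatorname{Re}\xi>0$ and $\operatorname{Im}\xi\ne0$. The function $\mathbf ae^{\xi x}+S(\xi)\mathbf ae^{-\xi x}$ satisfies the vertex conditions, where, respectively,

$$
S(\xi)=\frac{2\xi}{N\xi+\alpha}\,\mathcal I-I,\qquad S(\xi)=I-\frac{2}{N+\lambda\xi}\,\mathcal I, \tag{2.1}
$$

and $\mathcal I$ is the matrix with all entries equal to one. Since $\xi$ is not real, $S(\xi)$ is invertible and its off-diagonal entries are nonzero. Its diagonal entries vanish only for the transparent vertex. We put

$$
\mathbf b=S(\zeta)\mathbf a .
$$

### 2.2 Review of the results on collisions

For the cubic equation on the line, the splitting of a fast soliton by a $\delta$-potential was described in [10] in the repulsive case and in [6] in the attractive case. The analogous result on a star graph is in [1]. These descriptions hold up to times of order $\log v$ after the collision, with errors that vanish as $v\to\infty$. The motion of a soliton across a weak $\delta$-potential was studied in [11]. Confinement and orbital stability of solitons on metric graphs are treated in [4]. For even data the cubic equation with a $\delta$-potential is integrable [7], but a single incoming soliton is not even.

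Collisions of two solitons for non-integrable NLS equations have been described in perturbative regimes: a large soliton with a small one [16], and two slow solitons of equal mass [15]. To our knowledge, neither Theorem 1.1 nor Theorem 1.2 was known outside such regimes.

### 2.3 The linearized operator

Define

$$
\mathcal L(\tau)=-\partial_y^2+\kappa^2+\tau\sigma_3-V,\qquad
V=\frac{\varphi^{p-1}}2\begin{pmatrix}p+1&p-1\\p-1&p+1\end{pmatrix},\qquad \sigma_3=\operatorname{diag}(1,-1).
$$

If $\mathcal L(\tau)f=0$, then $e^{i\Theta}\big(e^{i\tau t}f_1(y)+\overline{e^{i\tau t}f_2(y)}\big)$ solves the linearized equation

$$
iw_t+w_{xx}+F'(Q)w=0. \tag{2.2}
$$

We use the following theorem of Weinstein [17], valid for $1<p<5$.

**(W)** *The generalized kernel $\mathcal N$ of $\mathcal H=\sigma_3\mathcal L(0)$ has dimension four. One has $H^1(\mathbb R;\mathbb C^2)=\mathcal N\oplus\mathcal M$, where $\mathcal M=(\sigma_3\mathcal N)^\perp$. On $\mathcal M$ the form $\|f\|_E^2=(\mathcal L(0)f,f)$ is equivalent to $\|f\|_{H^1}^2$.*

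The linearized flow preserves $\mathcal M$ and this form. Hence $\mathcal H$ is self-adjoint on $(\mathcal M,\|\cdot\|_E)$, and $\mathcal L(\tau)=\sigma_3(\tau+\mathcal H)$ is invertible for non-real $\tau$.

We write $\tau=\eta^2-\kappa^2$ and $\eta'=(2\kappa^2-\eta^2)^{1/2}$. On the connected set

$$
D=\{\operatorname{Re}\eta>0,\ \operatorname{Re}\eta^2<\kappa^2\}
$$

we have $\operatorname{Re}\eta'>\operatorname{Re}\eta$. This set contains the points $\kappa-2iv$, $v>0$.

**Lemma 2.1.** *There is a meromorphic family $m(y,\eta)$, $\eta\in D$, such that $\mathcal L(\tau)(e^{\eta y}m)=0$. Locally uniformly in $\eta$ away from the poles, $m$ and $m'$ are bounded in $y$, and*

$$
|m-(1,0)|+|m'|=O(e^{\delta y})\qquad(y\to-\infty).
$$

*The line $\operatorname{Re}\eta=\kappa$ contains finitely many poles, and none if $p=3$.*

**Proof.** We solve $m=(1,0)+\mathcal K(\eta)m$, where

$$
(\mathcal Km)_1=-\int_{-\infty}^y\frac{1-e^{-2\eta(y-s)}}{2\eta}(Vm)_1\,ds,\qquad
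(\mathcal Km)_2=\int_{\mathbb R}\frac{e^{-\eta'|y-s|-\eta(y-s)}}{2\eta'}(Vm)_2\,ds .
$$

Consider the space of continuous functions with norm $\sup e^{-\delta|y|}|m|$. There $\mathcal K$ is compact and holomorphic on the union of $D$ with a small disc centered at $\kappa$. Its norm tends to zero as $|\operatorname{Im}\eta|\to\infty$ with $\operatorname{Re}\eta=\kappa$. The analytic Fredholm theorem gives the meromorphic family and the finiteness of the number of poles. For $\eta\in D$ the kernels are bounded, and the asserted bounds follow from the equation.

For $p=3$, a direct computation shows that we can take

$$
m=(\eta+\kappa)^{-2}\big((\eta-\kappa\tanh\kappa y)^2,\ -\kappa^2\operatorname{sech}^2\kappa y\big).\qquad\square
$$

We define $\mathcal X_p$ as the set of ratios $v/\kappa$ for which $\kappa-2iv$ is a pole. By scaling, it depends only on $p$.

Next let $3<p<5$ and $\eta_*=\frac{p-1}2\kappa$, so that $\eta_*>\kappa$. For $0<\operatorname{Re}\eta<\eta_*$ and $\operatorname{Im}\eta<0$, put

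$$
h=V(e^{-\eta y},0),\qquad g=(e^{-\eta y},0)+\mathcal L(\tau)^{-1}h,\qquad r(\eta)=\frac1{2\eta}\int e^{-\eta y}(Vg)_1\,dy .
$$

Then $\mathcal L(\tau)g=0$, and the reflection coefficient $r$ is holomorphic.

The two components of $\mathcal L(\tau)^{-1}h$ are the convolutions of those of $Vg$ with $e^{-\eta|y|}/2\eta$ and $e^{-\eta'|y|}/2\eta'$. At the point $\eta_0=\kappa-2iv$ we have $|Vg|\lesssim e^{-(p-2)\kappa|y|}$, with $p-2>1$. Hence, at this point,

$$
|g|\lesssim e^{-\kappa y}\ \ (y\in\mathbb R),\qquad g=\big(e^{-\eta_0y}+r(\eta_0)e^{\eta_0y},\,0\big)+O(e^{(\kappa+\delta)y})\ \ (y\le0). \tag{2.3}
$$

These estimates can be differentiated.

**Lemma 2.2.** *For $3<p<5$, the function $r$ does not vanish identically.*

**Proof.** Since $V$ is symmetric,

$$
2\eta\,r(\eta)=\int V_{11}e^{-2\eta y}dy+\int h\cdot\mathcal L(\tau)^{-1}h\,dy .
$$

Let $\eta=\eta_*-(1+i)s$ with $s\downarrow0$. Then $\tau$ tends nontangentially to $\tau_*=\eta_*^2-\kappa^2>0$, and $h$ tends in $H^1$ to a real function $h_*$.

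As $y\to-\infty$, $V_{11}$ is asymptotic to a positive multiple of $e^{2\eta_*y}$. So the first integral, multiplied by $\tau_*-\tau$, has a positive limit.

By (W) and the spectral theorem, $(\tau-\tau_*)\mathcal L(\tau)^{-1}h$ tends to the projection $f$ of $\sigma_3h_*$ on $\ker(\tau_*+\mathcal H)$, which may be zero. This projection is $E$-orthogonal, so

$$
\|f\|_E^2=(\mathcal L(0)f,\sigma_3h_*)=-\tau_*(f,h_*).
$$

Thus the second integral, multiplied by $\tau_*-\tau$, tends to $\|f\|_E^2/\tau_*\ge0$. It follows that $(\tau_*-\tau)r(\eta)$ has a nonzero limit. $\square$

We define $\mathcal Y_p$ as the set of ratios $v/\kappa$ for which $r(\kappa-2iv)=0$ or $2v/\kappa\in\mathcal X_p$. By Lemmas 2.1 and 2.2, it has no accumulation point in $(0,\infty)$.

## 3 Incoming solutions

The construction uses the compactness method of [13]. Put $\mathbf V(t)\mathbf W=\big(\chi F'(a_jQ)w_j\big)_j$.

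**Lemma 3.1.** *For every $\delta>0$ there are $C,T$ with the following property. If $i\partial_t\mathbf W-\mathbf H\mathbf W+\mathbf V\mathbf W=\mathbf f$ and $s\le t\le-T$, then*

$$
\|\mathbf W(t)\|_X\le Ce^{\delta(t-s)}\|\mathbf W(s)\|_X+C\int_s^te^{\delta(t-s')}\|\mathbf f(s')\|_X\,ds'.
$$

**Proof.** Let $\vartheta=\chi(2x/(v|t|))$ on the edges with $a_j\ne0$, and $\vartheta=0$ on the others. For a large constant $\Lambda$, define

$$
\mathcal F=\mathfrak h(\mathbf W)-\operatorname{Re}(\mathbf V\mathbf W,\mathbf W)+\sum_j\int\Big[\big(\kappa^2+v^2+\Lambda(1-\vartheta)\big)|w_j|^2+2v\vartheta\operatorname{Im}(\bar w_jw_j')\Big]dx .
$$

Where $\vartheta=1$, this is the conserved form of (2.2) appearing in (W), written in the frame of the soliton. Where $\vartheta=0$, it is a conserved form of $e^{-it\mathbf H}$, up to the term containing $\mathbf V$. The derivatives of $\vartheta$ are $O(|t|^{-1})$, and $\mathbf V$ is exponentially small where $\vartheta\neq1$. Therefore

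$$
\dot{\mathcal F}\le C|t|^{-1}\|\mathbf W\|_X^2+C\|\mathbf W\|_X\|\mathbf f\|_X .
$$

Let the vector $\mathbf n(t)$ collect the symplectic products of the functions $\vartheta w_j$ with a basis of $\mathcal N$, carried along by the corresponding soliton. Then

$$
\dot{\mathbf n}=J\mathbf n+O\big(|t|^{-1}\|\mathbf W\|_X+\|\mathbf f\|_X\big),
$$

with a constant nilpotent matrix $J$. Choose a Euclidean norm in which $\|J\|\le\delta/4$.

By (W) and a partition of unity on the scale $|t|$, we have $\mathcal F\ge c\|\mathbf W\|_X^2-C_1|\mathbf n|^2$ for large $|t|$. The constant $\Lambda$ absorbs the vertex term of $\mathfrak h$. Hence $\mathcal F_1=\mathcal F+2C_1|\mathbf n|^2$ is equivalent to $\|\mathbf W\|_X^2$ and dominates $C_1|\mathbf n|^2$. For large $|t|$ we get $\dot{\mathcal F}_1\le2\delta\mathcal F_1+C\|\mathbf f\|_X\mathcal F_1^{1/2}$, and the lemma follows. $\square$

**Proposition 3.2.**

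*(i) Let $t_n\to-\infty$, and let $\mathbf U_n$ be the solution with $\mathbf U_n(t_n)=\chi\mathbf aQ(t_n)$. Then $\|\mathbf U_n-\mathbf aQ\|_{H^1}\le Ce^{\nu t}$ on $[t_n,0]$. A subsequence converges locally uniformly to an incoming solution.*

*(ii) Every incoming solution satisfies, for $t\le0$ and every $q<\bar p$,*

$$
\|u_j-a_jQ-b_j\varepsilon e^{-\zeta x}\|_{H^1(\mathbb R_+)}\lesssim|\varepsilon|^q . \tag{3.1}
$$

**Proof.** By (2.1), the function

$$
\mathbf U^{(1)}=\chi\mathbf aQ+\mathbf Z,\qquad \mathbf Z=\varepsilon\big[(1-\chi)\mathbf ae^{\zeta x}+\mathbf be^{-\zeta x}\big],
$$

satisfies the vertex conditions. Moreover,

$$
(i\partial_t-\mathbf H)\mathbf U^{(1)}=-\chi F(\mathbf aQ)+O_X(|\varepsilon|^p),\qquad \|\mathbf V\mathbf Z\|_X\lesssim|t|\,|\varepsilon|^{\bar p}.
$$

Since $|Q_x|\lesssim|Q|$, for $d$ bounded in $H^1$ we have

$$
\|F(Q+d)-F(Q)-F'(Q)d\|_{H^1}\lesssim\|d\|_{H^1}^{\bar p}.
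$$

To check this, treat separately the sets $|d|\le|Q|/2$ and $|d|>|Q|/2$. We use this bound for $x\ge2$ on the edges with $a_j\neq0$. Elsewhere we use $\|F(u)\|_{H^1}\lesssim\|u\|_{H^1}^p$.

It follows that, for a solution $\mathbf U$, the difference $\mathbf W=\mathbf U-\mathbf U^{(1)}$ satisfies the equation of Lemma 3.1 with

$$
\|\mathbf f\|_X\lesssim|t|\,|\varepsilon|^{\bar p}+\|\mathbf W\|_X^{\bar p}.
$$

In case (i), $\|\mathbf W(t_n)\|_X\lesssim e^{\nu t_n}$. Lemma 3.1 with $\delta<\nu$ and a continuity argument give the asserted bound. The solutions are uniformly bounded in $X$, so the Arzelà–Ascoli theorem gives the limit.

In case (ii), suppose that $\|\mathbf W\|_X\lesssim e^{\delta_0t}$. Lemma 3.1 with $\delta<\min(\delta_0,\nu)$ and $s\to-\infty$ gives $\|\mathbf W\|_X\lesssim e^{\bar p\delta_0t}+|t||\varepsilon|^{\bar p}$. Finitely many iterations yield (3.1). $\square$

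For Theorem 1.2 we need the next term. It is a wave which bounces off the vertex, then off the soliton, and then off the vertex again. Put

$$
\zeta_1=\kappa-3iv,\qquad \varepsilon_1=Ae^{i\zeta_1^2t},\qquad \tau_0=\eta_0^2-\kappa^2,\qquad \mathbf b'=r(\eta_0)S(\zeta_1)\mathbf b .
$$

With $g$ as in (2.3) and $k_j=Ab_j/a_j$, define

$$
d_j=a_je^{i\Theta}\Big(k_je^{i\tau_0t}g_1(y)+\overline{k_je^{i\tau_0t}g_2(y)}\Big).
$$

This function solves the equation linearized at $a_jQ$. It satisfies

$$
|d_j|\lesssim|\varepsilon|^2e^{-\kappa y}\simeq|\varepsilon|e^{-\kappa x}.
$$

**Proposition 3.3.** *Let $3<p<5$, and let $|a_j|=1$ for all $j$. Every incoming solution satisfies, for $t\le0$,*

$$
\|u_j-a_jQ-d_j-b_j'\varepsilon_1e^{-\zeta_1x}\|_{H^1(\mathbb R_+)}\lesssim|\varepsilon|^{3+\delta}. \tag{3.2}
$$

**Proof.** By (2.3), on $[0,2]$ the function $a_jQ+d_j+b_j'\varepsilon_1e^{-\zeta_1x}$ equals

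$$
\varepsilon\big(a_je^{\zeta x}+b_je^{-\zeta x}\big)+\varepsilon_1\big(r(\eta_0)b_je^{\zeta_1x}+b_j'e^{-\zeta_1x}\big)
$$

up to an error $O(|\varepsilon|^{3+\delta})$, together with its derivatives. The displayed function satisfies the vertex conditions. Subtract $1-\chi$ times the error, and call the result $\mathbf U^{(2)}$.

The residual of $\mathbf U^{(2)}$ in (1.1) lies in $X$. Apart from terms $O(|\varepsilon|^{3+\delta})$ on $[0,2]$, the residual and its derivative are bounded by

$$
|Q|^{p-2}|\varepsilon|^2e^{-2\kappa x}+|\varepsilon|^pe^{-p\kappa x}+|Q|^{p-1}|\varepsilon|^3e^{-\kappa x}.
$$

Since $|Q|\lesssim\min(1,|\varepsilon|e^{\kappa x})$, the residual is $O(|\varepsilon|^{3+\delta})$ in $X$. Hence $\mathbf W=\mathbf U-\mathbf U^{(2)}$ satisfies the equation of Lemma 3.1 with

$$
\|\mathbf f\|_X\lesssim|\varepsilon|^{3+\delta}+(|\varepsilon|+\|\mathbf W\|_X)\|\mathbf W\|_X .
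$$

We conclude by iteration, as before. $\square$

## 4 Decay of solutions that emit no fast mass

In Subsections 4.1 and 4.2 no vertex condition is used. The function $u$ is a scalar solution of $iu_t+u_{xx}+F(u)=0$, continuous and bounded in $H^1$, on the region $x>c_0t_+$. Here $c_0>0$ and $t_+=\max(t,0)$. We put

$$
n(t,x)=\int_x^\infty|u(t,x')|^2dx' .
$$

We use two consequences of the local conservation of mass and momentum. First, for a Lipschitz path $\gamma(t)$ in the closure of the region,

$$
\frac d{dt}\|(x-\gamma)_+u\|\le(2+|\dot\gamma|)\,\|u\|_{H^1(x>\gamma)}. \tag{4.1}
$$

Second, let $W=\ell(t)\psi(Y)$ with $Y=(x-ct)/\ell(t)$. Assume that $W$ is supported in the region, and that $\psi$ is convex with $\psi''$ compactly supported. Then

$$
\begin{aligned}
\frac{d^2}{dt^2}\int W|u|^2={}&\int\frac{\psi''}{\ell}\big|2u_x-i(c+Y\dot\ell)u\big|^2\\
&+\int\Big[\ddot\ell\,(\psi-Y\psi')-\frac{\psi''''}{\ell^3}\Big]|u|^2-\frac{2(p-1)}{p+1}\int\frac{\psi''}{\ell}|u|^{p+1}.
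\end{aligned}\tag{4.2}
$$

On an interval of length at least one carrying mass $\mathfrak m$, the $H^1$-bound gives $|u|^2\lesssim\mathfrak m^{1/2}$. Hence, on such an interval,

$$
\int|u|^{p+1}\lesssim\mathfrak m^{1+\beta}.
$$

### 4.1 Polynomial decay

The last term of (4.2) need not be integrable in time, because small solitons may travel along the line $x=ct$. We avoid them by maximizing over the line.

**Lemma 4.1.** *Let $c_2>c_0$. Assume that, for $t\ge1$,*

$$
\|u\|_{H^1(x>c_0t)}\le C_0,\qquad \|xu\|_{L^2(x>c_0t)}\le C_0t .
$$

*Put $M=\liminf_{s\to\infty}n(s,c_0s)$. There are $C,T$, depending only on $p,c_0,c_2,C_0$, such that*

$$
\int(x-c_2t)_+|u|^2dx\le C\big(t^{1-\beta/2}+M^{1/2}t\big),\qquad t\ge T .
$$

**Proof.** Take a smooth convex $\psi$ with $\psi(Y)=Y_+$ for $|Y|\ge1$, and let $\ell=\sqrt t$. Fix $c_1\in(c_0,c_2)$. For $c\ge c_1$ and large $t$, put $\Phi(t,c)=\int W|u|^2$. This function is nonincreasing in $c$, and

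$$
0\le\Phi(t,c)\le Ct\,n(t,c_0t)^{1/2}.
$$

Define

$$
\mathcal J(t)=\max_{c\ge c_1}\big[\Phi(t,c)-\Lambda t\,(c_2-c)_+^2\big].
$$

For $\Lambda$ large, the maximum is attained at some $c_*\in[\frac{c_1+c_2}2,c_2]$.

Compare $c_*$ with $c_*\pm3\ell/t$. Maximality gives

$$
\int\ell\,\big[\psi(Y+3)+\psi(Y-3)-2\psi(Y)\big]|u|^2dx\le18\Lambda .
$$

The bracket is nonnegative, and it is at least $2$ for $|Y|\le1$. So the mass in $|x-c_*t|\le\ell$ is at most $9\Lambda/\ell$. By (4.2),

$$
\partial_t^2\Phi(t,c_*)\ge-C(\ell^{-4}+\ell^{-2-\beta})\ge-Ct^{-1-\beta/2}.
$$

Thus, at each time, $\mathcal J$ is touched from below by a $C^2$ function which satisfies this inequality at that time. Consequently $\mathcal J(t)-C't^{1-\beta/2}$ is convex. Its slope at infinity is at most $CM^{1/2}$, and so is its slope everywhere. Since $\mathcal J(t)\ge\Phi(t,c_2)\ge\int(x-c_2t)_+|u|^2$, the lemma follows. $\square$

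In the next two lemmas we assume that, for some $\nu_0>0$,

$$
\|u(t)\|_{H^1(\mathbb R_+)}\lesssim e^{\nu_0t}\quad(t\le0),\qquad\liminf_{t\to+\infty}n(t,c_0t)=0. \tag{4.3}
$$

Integrate (4.1) from $-\infty$, first with truncated weights. We obtain $\|xu\|\lesssim e^{\nu_0t}$ for $t\le0$, and $\|xu\|_{L^2(x>c_0t)}\lesssim1+t$ for $t\ge0$.

**Lemma 4.2.** *Assume (4.3). For every $\gamma>0$ and $c>c_0$,*

$$
n(t,x)\lesssim(1+x+|t|)^{-\gamma}\qquad\text{for }x\ge ct_+ . \tag{4.4}
$$

*Moreover, for $c_0<c_1<c_2$,*

$$
\int_1^\infty t^{-1}\|u_x\|_{L^2(c_1t<x<c_2t)}\,dt<\infty. \tag{4.5}
$$

**Proof.** By Lemma 4.1 and the moment bound, $n(t,x)\lesssim\min(t^{-\beta/2},t^2/x^2)$ for $x\ge ct$, $t\geq1$. Together with the bounds for $t\le1$, this gives (4.4) for some $\gamma>0$ and all $c>c_0$. We show that $\gamma$ can be replaced by $\gamma'=\min(\gamma+2,(1+\beta)\gamma)$.

Let $c_0<c_1<c_2<c_3<c$. Take a convex $\psi$ which vanishes on $(-\infty,c_1]$ and is affine with slope one on $[c_2,\infty)$. For $R\ge1$ and $s=t+R\ge R/2$, put

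$$
I(s)=\int s\,\psi(x/s)\,|u|^2dx .
$$

The mass on the support of $\psi''(x/s)$ is $O(s^{-\gamma})$. Formula (4.2), with $\ell=s$ and center $x=0$, gives

$$
I''\ge\int\frac{\psi''}s\Big|2u_x-i\frac xsu\Big|^2-Cs^{-1-\gamma'}. \tag{4.6}
$$

Since $I(s)=o(s)$, it follows that $I'(s)\le Cs^{-\gamma'}$. Also $I(R/2)\lesssim e^{-\nu_0R}$. Hence $I(s)\lesssim sR^{-\gamma'}$, and therefore

$$
n(t,c_3(t+R))\lesssim R^{-\gamma'}\qquad(t\ge-R/2).
$$

Now let $x\ge ct_+$, and let $\delta$ be small. If $t\le-\delta x$, the claim follows from (4.3). Otherwise take $R=2\delta x$, so that $c_3(t+R)\le x$. This proves (4.4) with $\gamma'$, and by iteration with every exponent.

Finally, take $R=1$. By (4.4), $I'(s)$ decays faster than any power. Integrating (4.6) over dyadic intervals, with $\psi''>0$ on the desired range of speeds, gives (4.5). $\square$

### 4.2 Exponential decay

For $c_0<c_1<c_2$, let $\chi_*(t,x)$ be a smooth function of $x/\max(t,1)$. It equals $0$ when this ratio is at most $c_1$, and $1$ when it is at least $c_2$. Extend $z=\chi_*u$ by zero to the line. By (4.3) and Lemma 4.2,

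$$
iz_t+z_{xx}=f\in L^1_tL^2_x,\qquad\|z(t)\|\to0\quad(t\to\pm\infty).
$$

Hence both Duhamel formulas hold:

$$
z(t)=-i\int_{-\infty}^te^{i(t-s)\partial_x^2}f(s)\,ds=i\int_t^\infty e^{i(t-s)\partial_x^2}f(s)\,ds. \tag{4.7}
$$

**Lemma 4.3.** *Assume (4.3), and let $c_3>c_0$. There is $a>0$ such that $n(t,x)\lesssim e^{-a(x-c_3t)}$ for $x\ge c_3t_+$.*

**Proof.** Choose $c_2<c_3$. For $c\in[c_2,c_3]$, put

$$
E(c,R)=\sup_t\|z(t)\|_{L^2(x>ct+R)}.
$$

By (4.3) and (4.4), $E(c,R)\to0$ as $R\to\infty$, uniformly in $c$. We claim that, for large $R$ and $0<\delta\le1$,

$$
E(c+2\delta,(1+3\delta)R)\le Ce^{-a_0\delta^2R}+CE(c,R)^{1+\beta}, \tag{4.8}
$$

with $C$ and $a_0>0$ independent of $c,\delta,R$.

*Step 1: a linear estimate.* Let

$$
P(k)=\sqrt{R/\pi}\int_0^\infty e^{-R(k-k')^2}dk' .
$$

Then $P(k)+P(-k)=1$ and $|P(k+i\mu)|\le e^{R\mu^2-Rk_-^2}$. For $\theta\ge0$, the multipliers $P(\pm k)e^{\pm i\theta k^2}$ are therefore bounded by $\exp(\mu^2(R+\theta^2/R))$ on the line $\operatorname{Im}k=\mu>0$.

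Conjugate these operators with $e^{\mu x}$ and optimize in $\mu$. From $L^2(x<x_0-d)$ to $L^2(x>x_0)$, their norm is at most

$$
\exp\Big(-\frac{d^2R}{4(R^2+\theta^2)}\Big)\le e^{-\delta^2R/4}\qquad\text{if }d\ge\delta(R+\theta). \tag{4.9}
$$

*Step 2: proof of (4.8).* For $t\le-R$ the required bound follows from (4.3). Let $t\ge-R$, and pass to the Galilean frame moving with speed $c+\delta$. Split $z(t)$ by the multipliers $P(k)$ and $P(-k)$. Apply the second formula of (4.7) to the first part, and the first formula to the second part. We divide the source $f$ into three pieces.

- The piece with $s\le-R$ has norm $O(e^{-\nu_0R})$ in $L^1L^2$.
- Consider the piece with $s\ge-R$ and $x>cs+R$. The times $s\le-(R-c_2)/c$ contribute an amount exponentially small in $R$. At later times $f=-F(z)$ on this region, and
$$
\|f(s)\|_{L^2(x>cs+R)}\lesssim E(c,R)^{1+\beta}\,\|z(s)\|_{L^\infty}^{(p-1)/2}.
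$$
The last factor is integrable in $s$, by (4.4).
- Consider the piece with $s\ge-R$ and $x\le cs+R$. In the moving frame, its distance from the region $x>(c+2\delta)t+(1+3\delta)R$ is
$$
\delta(t+s+3R)\ge\delta(R+|t-s|).
$$
By (4.9), it contributes at most $e^{-\delta^2R/4}\|f\|_{L^1L^2}$.

This proves (4.8).

*Step 3: iteration.* Let $\omega=1+\beta/2$ and $\delta_k=\delta\omega^{-k/2}$. Define

$$
c^{(0)}=c_3,\quad R_0=R,\qquad c^{(k+1)}=c^{(k)}-2\delta_k,\quad R_{k+1}=R_k/(1+3\delta_k).
$$

Fix $\delta$ so small that $c^{(k)}\ge c_2$ and $R_k\ge R/2$ for all $k$. Put $E_k=E(c^{(k)},R_k)$ and $L_k=\frac14a_0\delta^2R\,\omega^{-k}$. By (4.8),

$$
E_k\le Ce^{-2L_k}+CE_{k+1}^{1+\beta}.
$$

Since $1+\beta>\omega$, there is a constant $L_*$ such that $E_{k+1}\le e^{-L_{k+1}}$ implies $E_k\le e^{-L_k}$ whenever $L_k\ge L_*$.

Choose $K$ with $L_*\le L_K<\omega L_*$. For large $R$ we have $E_K\le e^{-\omega L_*}\le e^{-L_K}$. Descending in $k$, we get $E_0\le e^{-L_0}$. Together with (4.3), this proves the lemma. $\square$

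### 4.3 The rate of decay for incoming solutions

The next lemma is a variant of an estimate in [12].

**Lemma 4.4.** *Let $z$ satisfy (4.7) with $f\in L^1L^2$. Suppose that $e^{\mu(x-ct)+\delta|t|}f\in L^1L^2$ for some $\mu,\delta>0$. Then*

$$
\|e^{\mu(x-ct)}z(t)\|\lesssim e^{-\delta|t|/2}.
$$

**Proof.** By Hölder's inequality, $e^{\mu'(x-\tilde cs)}f\in L^1L^2$ uniformly for $0\le\mu'\le\mu$ and $|\tilde c-c|\le\delta/\mu$. Take the Fourier transform of (4.7) in $x$. For $k=k_1+i\mu'$ we have

$$
|e^{-ik^2(t-s)}|=e^{2\mu'k_1(t-s)}.
$$

So the first integral extends holomorphically to the part of the strip $0<\mu'<\mu$ where $2k_1<c+\delta/\mu$. The second extends to the part where $2k_1>c-\delta/\mu$.

Both extensions have the boundary value $\hat z(t)$, so they agree on the overlap. Use the first for $2k_1\le\tilde c$ and the second for $2k_1\ge\tilde c$. The resulting function has $L^2$-norm $O(e^{\mu'\tilde ct})$ on each horizontal line. The Paley–Wiener theorem gives $\|e^{\mu x}z(t)\|\lesssim e^{\mu\tilde ct}$. Take $\tilde c=c\pm\delta/2\mu$. $\square$

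**Proposition 4.5.** *Let $\mathbf U$ be an incoming solution with $M_j(c_0)=0$. Let $w=u_j-a_jQ$ and $c>c_0$. Then*

$$
\sup_{t\in\mathbb R}\|e^{\mu(x-ct)}w(t)\|_{L^2(\mathbb R_+)}<\infty\qquad\text{for }0\le\mu<\mu_*, \tag{4.10}
$$

*where*

$$
\mu_*=\frac\nu c\quad\text{if }a_j=0,\qquad\mu_*=\min\Big(\frac\nu c,\frac{\bar p\,\nu}{2v+c}\Big)\quad\text{if }a_j\neq0 .
$$

**Proof.** If $a_j=0$, then $u_j$ satisfies (4.3), by (3.1). If $a_j\ne0$, then $u_j$ is exponentially small in $H^1(x>3v|t|)$ for $t\le0$. In this case (4.3) holds after the Galilean transformation $x\mapsto x+3vt$, with $c_0$ replaced by $c_0+3v$. In both cases Lemmas 4.2 and 4.3 apply.

Choose $c_0<c_1<c_2<c$, and put $z=\chi_*w$. For $t\geq0$ the function $Q$ is exponentially small on $\mathbb R_+$. Hence $z$ satisfies (4.7), with $f\in L^1L^2$ given by

$$
f=f_1-\chi_*\big(F(a_jQ+w)-F(a_jQ)\big).
$$

Here $f_1$ contains the derivatives of $\chi_*$.

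Write $x_c=x-ct$. We say that $\mu>0$ is *admissible* if $\|e^{\mu x_c}w\|\lesssim e^{-\delta|t|}$ for some $\delta>0$. Small values of $\mu$ are admissible. For $t\ge0$ this follows from Lemma 4.3 with a speed less than $c$. For $t\le0$ it follows by interpolating Lemma 4.3 with $\|w\|\lesssim e^{\nu t}$.

Fix $\bar\mu<\mu_*$. Suppose that $\mu$ is admissible, and let $\mu<\mu'\le\bar\mu$. We estimate $e^{\mu'x_c}f$.

The term $f_1$ is supported in $x\le c_2t$ for $t\ge1$. For $t\le1$ it is $O(e^{\nu t})$ and is supported in a bounded interval. Since $c_2<c$ and $\mu'c<\nu$, the function $e^{\mu'x_c}f_1$ decays exponentially in $|t|$. The same holds for $e^{\mu'x_c}(w-z)$.

The remaining part of $f$ is bounded by $C\big(|w|^{p-1}+|a_jQ|^{p-1}\big)|w|$. By admissibility and the $H^1$-bound,

$$
|w|^{p-1}\lesssim e^{-\frac{p-1}2\mu(x_c)_+}.
$$

If $a_j\neq0$, let $\Omega=\{t\le0,\ x\le(2v+\delta)|t|\}$. Choose $\delta>0$ and $q<\bar p$ so that $\bar\mu(2v+c+\delta)<q\nu$. Outside $\Omega$ we have $|Q|^{p-1}\lesssim e^{-\theta(x_c)_+}$, with a fixed $\theta>0$. Inside $\Omega$, (3.1) shows that the $L^2$-norm of $e^{\mu'x_c}w$ is at most a constant times

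$$
(1+|t|)\Big(e^{(\mu'c-\nu)|t|}+e^{(\mu'(2v+c+\delta)-q\nu)|t|}\Big),
$$

which decays exponentially.

Thus Lemma 4.4 applies, and $\mu'$ is admissible, as soon as $\mu'-\mu\le\min(\theta,\frac{p-1}2\mu)$. We reach $\bar\mu$ in finitely many steps. Smaller exponents follow by interpolation. $\square$

## 5 Inelasticity on a star graph

### 5.1 The transmitted mass

**Proof of Theorem 1.1 (i).** Let $j\ge2$. Then $a_j=0$, and $b_j\ne0$ by (2.1). Suppose that $M_j(c_0)=0$ for some $c_0<2v$, and fix $c\in(c_0,2v)$.

For small $\delta>0$ and $t\to-\infty$, (3.1) and (4.10) give

$$
e^{-(\nu+\kappa\delta)|t|}\lesssim\|u_j(t)\|_{L^2(x>\delta|t|)}\lesssim e^{-\mu(c+\delta)|t|}
$$

for every $\mu<\nu/c$. Letting $\mu\to\nu/c$, we obtain $\nu/c\le\kappa$, that is, $c\ge2v$. This is a contradiction. $\square$

### 5.2 An identity on an edge with an incoming soliton

Let $a_j\ne0$. After multiplying $\mathbf U$ by a constant phase we may assume that $a_j=1$. Put

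$$
w=u_j-Q,\qquad\mathcal R=F(Q+w)-F(Q)-F'(Q)w .
$$

Let $\xi=\sigma-iv'$ be such that $\eta=\xi-iv$ lies in $D$ and is not a pole of $m$. Define

$$
\Psi_1=e^{\xi x-i\xi^2t}\,m_1(y,\eta),\qquad\Psi_2=e^{\xi x-i\xi^2t}\,e^{2i\Theta}m_2(y,\eta).
$$

These functions satisfy $|\Psi_{1,2}|\lesssim e^{\sigma(x-2v't)}$. Note that $e^{\xi x-i\xi^2t}=e^{-i\Theta}e^{\eta y-i\tau t}$. Set

$$
I[w]=\int\chi\,(\Psi_1w-\Psi_2\bar w)\,dx .
$$

The equation $\mathcal L(\tau)(e^{\eta y}m)=0$ gives

$$
\frac d{dt}I[w]=B[w]+K, \tag{5.1}
$$

where

$$
B[w]=i\int\big[(\chi''\Psi_1+2\chi'\partial_x\Psi_1)w+(\chi''\Psi_2+2\chi'\partial_x\Psi_2)\bar w\big]dx,\qquad K=i\int\chi\,(\Psi_1\mathcal R+\Psi_2\bar{\mathcal R})\,dx .
$$

Suppose that (4.10) holds, that $c<2v'$, and that $\sigma$ is small. Then $I[w]\to0$ as $t\to+\infty$, by (4.10) with $\mu$ slightly larger than $\sigma$. Also $I[w]\to0$ as $t\to-\infty$, by interpolation between (4.10) and $\|w\|\lesssim e^{\nu t}$. Therefore

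$$
\int_{\mathbb R}\big(B[w]+K\big)\,dt=0\qquad\text{for small }\sigma>0. \tag{5.2}
$$

We will continue (5.2) analytically along a horizontal segment, until it meets a pole. The pole is produced as follows. Let $\zeta_*=\kappa-iv'$, and suppose that a function $\tilde w$ satisfies

$$
\tilde w=b\,e^{i\zeta_*^2t}\big(e^{-\zeta_*x}+O_{L^2(1,2)}(e^{\delta t})\big)\qquad(t\le0).
$$

By Lemma 2.1,

$$
B[\tilde w]=e^{i(\zeta_*^2-\xi^2)t}\Big(ib\,(\xi+\zeta_*)\int\chi'e^{(\xi-\zeta_*)x}dx+O(e^{\delta t})\Big).
$$

Hence $\int_{-\infty}^0B[\tilde w]\,dt$ is meromorphic near the segment $\{\sigma-iv':0<\sigma<\kappa\}$. If $b\ne0$ and $\zeta_*-iv$ is not a pole of $m$, then

$$
\Big|\int_{-\infty}^0B[\tilde w]\,dt\Big|\to\infty\qquad\text{as }\sigma\uparrow\kappa. \tag{5.3}
$$

### 5.3 The reflected mass

**Proof of Theorem 1.1 (ii).** Here $b_1\neq0$, by (2.1). Suppose that $M_1(c_0)=0$ for some $c_0<2v(\bar p-1)$. Fix $c\in(c_0,2v(\bar p-1))$. Then $\mu_*>\kappa$, so (4.10) holds with some $\mu>\kappa$. In particular,

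$$
\|e^{\mu y}w\|\lesssim|\varepsilon|^{\mu/\kappa}\qquad(t\le0). \tag{5.4}
$$

We take $v'=v$ and $\zeta_*=\zeta$. By (3.1), and since $v/\kappa\notin\mathcal X_p$, (5.3) holds with $\tilde w=w$.

We show that the other terms of (5.2) are meromorphic near the segment and stay bounded as $\sigma\uparrow\kappa$. For $t\ge0$ this follows from $|\mathcal R|\lesssim|w|$, from (4.10), and from $c<2v$.

For $t\le0$ we use the bounds

$$
|\Psi_{1,2}|\lesssim|\varepsilon|^{-2}e^{\kappa y},\qquad|\mathcal R|\lesssim\varphi(y)^{\bar p-2}|w|^2 .
$$

On $y\le0$, (3.1) gives

$$
\int_{y\le0}e^{\kappa y}|\mathcal R|\,dx\lesssim\int_{y\le0}e^{(\bar p-1)\kappa y}|w|^2dx\lesssim|\varepsilon|^{\bar p+1}+|\varepsilon|^{2q},
$$

where we take $1<q<\bar p$. On $y\ge0$, (5.4) gives

$$
\int_{y\ge0}e^{\kappa y}|\mathcal R|\,dx\lesssim\int_{y\ge0}e^{(3-\bar p)\kappa y}|w|^2dx\lesssim|\varepsilon|^{2\mu/\kappa}.
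$$

All three exponents exceed $2$. Hence $K=O(e^{\delta t})$, uniformly as $\sigma\uparrow\kappa$.

By analytic continuation, (5.2) holds on the whole segment. This contradicts (5.3). $\square$

### 5.4 Mass faster than the solitons

**Proof of Theorem 1.2.** Since $v/\kappa\notin\mathcal Y_p$ and the matrices (2.1) are invertible, we have $\mathbf b'\ne0$. Fix $j$ with $b_j'\neq0$, and normalize $a_j=1$.

Suppose that $M_j(c_0)=0$ for some $c_0<4v$. Fix $c$ with $\max(c_0,2v)<c<4v$. Then $\mu_*>\kappa/2$, so (4.10) holds with some $\mu>\kappa/2$. Since $c>2v$,

$$
\int e^{\kappa y}|w|^2dx\lesssim e^{\kappa(2v+c)t}\lesssim|\varepsilon|^{2+\delta}\qquad(t\le0). \tag{5.5}
$$

We take $v'=3v$ and $\zeta_*=\zeta_1$. On the segment we then have $\eta=\sigma-4iv$, and so

$$
\operatorname{Re}\tau\le-16v^2,\qquad\text{whereas}\qquad\operatorname{Re}\tau_0=-4v^2. \tag{5.6}
$$

The end point $\kappa-4iv$ is not a pole of $m$.

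For $t\le0$ write $w=d+\tilde w$, where $d=d_j$. By (3.2), $\|\tilde w\|_{H^1}\lesssim|\varepsilon|^3$, and (5.3) holds for $\tilde w$. Since $d$ solves (2.2), we have $\frac d{dt}I[d]=B[d]$. So, for small $\sigma$, (5.2) reads

$$
I[d](0)+\int_{-\infty}^0B[\tilde w]\,dt+\int_{-\infty}^0K\,dt+\int_0^\infty\big(B[w]+K\big)\,dt=0. \tag{5.7}
$$

It remains to show that the first, third and fourth terms are meromorphic near the segment and bounded as $\sigma\uparrow\kappa$.

*The fourth term.* We have $|\mathcal R|\lesssim|w|^2$. By (4.10), $|K|\lesssim e^{\sigma(c-6v)t}$, and clearly $|B[w]|\lesssim e^{-6\sigma vt}$. These bounds suffice.

*The first term.* Let $f=e^{\eta y}m$ and $g^*=(\bar g_2,\bar g_1)$. Then $I[d](0)$ is a linear combination of

$$
\int\chi\,f\cdot\sigma_3g\,dy\qquad\text{and}\qquad\int\chi\,f\cdot\sigma_3g^*\,dy .
$$

We have $(\tau-\tau_0)\,f\cdot\sigma_3g=(f'\cdot g-f\cdot g')'$. The same identity holds with $g^*$ and $-\bar\tau_0$ in place of $g$ and $\tau_0$. After integration by parts, both integrals become integrals over $[1,2]$, divided by $\tau-\tau_0$ or $\tau+\bar\tau_0$. By (5.6), these denominators do not vanish on the closed segment.

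*The third term.* For $t\le0$ we have $|\Psi_{1,2}|\lesssim|\varepsilon|^{-4}e^{\kappa y}$. Let $\mathcal R_2=\frac12F''(Q)(d,d)$. Then

$$
|\mathcal R-\mathcal R_2|\lesssim|Q|^{p-2}(|d|+|\tilde w|)|\tilde w|+|Q|^{p-3}|w|^3+|w|^p .
$$

Multiply by $e^{\kappa y}$ and integrate over $x>0$. Recall that $|d|\lesssim|\varepsilon|^2e^{-\kappa y}$, and that $e^{\kappa y}\gtrsim|\varepsilon|$ for $x>0$.

- The first summand contributes $O(|\varepsilon|^5)$.
- On $y\le0$, the other two contribute $O(|\varepsilon|^{p+1})$.
- On $y\ge0$ we have $|w|\lesssim|\varepsilon|^2$. There they contribute $O(|\varepsilon|^{4+\delta})$, by (5.5).

Since $p>3$, the part of $K$ coming from $\mathcal R-\mathcal R_2$ is $O(e^{\delta t})$, uniformly as $\sigma\uparrow\kappa$.

Next,

$$
e^{\kappa y}|\mathcal R_2|\lesssim|\varepsilon|^4\varphi^{p-2}e^{-\kappa y},
$$

and $\varphi^{p-2}e^{-\kappa y}$ decays exponentially at both ends of the line. So the part of $K$ coming from $\mathcal R_2$ is $O(e^{6v(\kappa-\sigma)t})$, and its time integral is meromorphic near the open segment.

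For $\sigma$ close to $\kappa$, replace $\chi$ by $1$ and integrate over all $y\in\mathbb R$. This changes that part of $K$ by $O(e^{\delta t})$. The result is a combination, with bounded coefficients, of the three exponentials

$$
e^{i(\tau'-\tau)t},\qquad\tau'\in\{2\tau_0,\ \tau_0-\bar\tau_0,\ -2\bar\tau_0\}.
$$

Here $\operatorname{Re}\tau'\ge-8v^2$. By (5.6), $|\tau'-\tau|\ge8v^2$, so the time integrals of these exponentials stay bounded.

Thus (5.7) holds on the whole segment, and this contradicts (5.3). $\square$

### 5.5 Solitons starting at a finite distance

**Proof of Theorem 1.3.** Suppose that the assertion fails. Then there are $t_n\to-\infty$ such that, for the solutions $\mathbf U_n$ of Proposition 3.2, the quantities $M_j(c)$ tend to zero. Passing to a subsequence, $\mathbf U_n$ converges to an incoming solution $\mathbf U$.

Apply (4.1) with $\gamma=3v|t|$ on $[t_n,0]$, and with $\gamma=0$ afterwards. By Proposition 3.2 (i), the $j$-th components of $\mathbf U_n$ satisfy the hypotheses of Lemma 4.1 with $c_0=c$, uniformly in $n$. That lemma and Fatou's lemma give, for every $c_2>c$,

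$$
\int(x-c_2t)_+|u_j|^2dx\lesssim t^{1-\beta/2}.
$$

Hence $M_j(c_3)=0$ for $\mathbf U$ and every $c_3>c$. The ranges of speeds in Theorems 1.1 and 1.2 are open, so this is a contradiction. $\square$

## 6 Applications to models on the line

### 6.1 The NLS-$\delta$ and NLS-$\delta'$ equations on the line

For $N=2$, the $\delta$-interaction is the potential $\alpha\delta(x)$ on the line. The $\delta'$-interaction becomes the usual one on the line after changing the sign of $u_2$. Theorem 1.1 therefore gives the following.

**Corollary 6.1.** *Consider the NLS equation on the line with a nonzero $\delta$- or $\delta'$-interaction, attractive or repulsive, and one incoming soliton. Assume that $p=3$, or that $1<p<5$ and $v/\kappa\notin\mathcal X_p$. Then there is $c>0$ such that*

$$
\liminf_{t\to+\infty}\int_{x>ct}|u|^2dx>0\qquad\text{and}\qquad\liminf_{t\to+\infty}\int_{x<-ct}|u|^2dx>0 .
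$$

*In particular, the solution is not asymptotic in $L^2$ to a single soliton or standing wave as $t\to+\infty$.*

So, in the cubic model of [9, 10], there is no speed at which the soliton is transmitted or reflected without loss.

### 6.2 Two solitons on the free line

By the symmetries of the equation, two solitons of equal mass and different velocities can be brought to the form $Q(t,x)$ and $e^{i\theta}Q(t,-x)$.

**Corollary 6.2.** *Let $3<p<5$, $v/\kappa\notin\mathcal Y_p$ and $\theta\in\mathbb R$. Let $u$ solve $iu_t+u_{xx}+|u|^{p-1}u=0$ on the line, with*

$$
\|u(t)-Q(t,\cdot)-e^{i\theta}Q(t,-\cdot)\|_{H^1(\mathbb R)}=O(e^{\delta t})\qquad(t\to-\infty).
$$

*Then, for every $0<c<4v$,*

$$
\liminf_{t\to+\infty}\int_{\pm x>ct}|u|^2dx>0 .
$$

*Consequently, as $t\to+\infty$, $u$ is not asymptotic in $L^2$ to a sum of two solitons with velocities $\pm2v$, even if arbitrary phases and shifts of size $o(t)$ are allowed.*

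**Proof.** The restrictions of $u$ to the two half-lines form an incoming solution for the transparent vertex, with $\mathbf a=(1,e^{i\theta})$. In this case $S(\xi)$ exchanges the two components. Hence $\mathbf b'=r(\eta_0)\mathbf a$, and the proof of Theorem 1.2 applies to both edges. For $c>2v$, the mass in $|x|>ct$ of a sum of two solitons with velocities $\pm2v$ tends to zero. This gives the last assertion. $\square$
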